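# A short proof that stability spaces of acyclic quivers are contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitrov and Katzarkov proved that the space of Bridgeland stability conditions of the acyclic triangular quiver is contractible. We give a short proof that uses no exceptional collections, no classification of representations and no surface model. Two flows push every compact set of stability conditions into a convex chamber. The same argument proves contractibility for every finite acyclic quiver.

## 1. Introduction

Let $Q$ be a finite acyclic quiver and $k$ a field. Let $\mathcal H$ be the category of finite-dimensional representations of $Q$ over $k$, and put $\mathcal D=D^b(\mathcal H)$.

**Theorem A** (Dimitrov–Katzarkov [DK2]). *Let $k$ be algebraically closed, and let $Q$ be the quiver with arrows $1\to2$, $2\to3$, $1\to3$. Then the space of all locally finite stability conditions on $\mathcal D$ is a contractible manifold. In particular, it is connected.*

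We deduce this from a more general statement.

**Theorem B.** *For every finite acyclic quiver $Q$ and every field $k$, the manifold $\operatorname{Stab}$ of stability conditions on $\mathcal D$ with the support property is contractible.*

The support property is automatic in the setting of Theorem A, as we show in Section 7.

### Previous results

We know of three proofs of Theorem A.

1. The original proof [DK2] starts from the theorem of [DK1] that every stability condition is generated by an exceptional triple (see also [RW]). It lists the triples and glues the corresponding regions case by case.
2. Haiden, Katzarkov and Kontsevich [HKK, Theorem 6.2] identify the stability space in affine type $A_n$ with $\mathbb C^{n+1}$. They use their correspondence between flat surfaces and stability conditions on Fukaya categories.
3. Qiu and Zhang [QZ] reprove contractibility in affine type $A$. They contract the locus of totally semistable stability conditions, which they describe using the Auslander–Reiten quiver. To reach this locus they use Qiu's flow [Q], which relies on the surface model.

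Contractibility is also known for Dynkin quivers [QW] and for Kronecker quivers [O, M, DK3]. Affine types $D$ and $E$ are left open in [QZ]. For a general connected acyclic quiver over an algebraically closed field, Otani and Wu [OW] prove connectedness.

### What is new

The proof below uses none of these results. Its only inputs from stability theory are Bridgeland's foundational results, recalled in Section 2. The proof of Theorem B uses only two properties of $\mathcal H$, whose objects we call *modules*.

* **(H1)** For modules $M,N$, we have $\operatorname{Hom}(M,N[p])=0$ unless $p\in\{0,1\}$. Consequently every object of $\mathcal D$ is a finite direct sum of shifts of modules.
* **(H2)** $\mathcal H$ has finite length and finitely many simple objects $S_1,\dots,S_n$.

To our knowledge, Theorem B is new in affine types $D$ and $E$, and for connected wild quivers with at least three vertices. We determine only the homotopy type, and do not recover the chamber description of [DK2] or the complex structure found in [HKK].

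The *width* of a stability condition is the length of the smallest interval containing the Harder–Narasimhan phases of all modules. If the width is at least $2$, an elementary consequence of (H1), Lemma 2, lets us lower the top of this interval without lowering the bottom. If the width is less than $2$, we centre the interval at $0$ and replace the central charge $Z$ by $Z+t\dim$. For large $t$ this lands in a convex chamber.

The strategy of flowing so as to decrease a difference of phases is due to Qiu [Q], who uses the global dimension function. Deforming only the real part of $Z$ is a standard technique [Ba, L]. The supremum over filtrations in Lemma 2 is a classical device from the theory of additive length functions (cf. [V]).

## 2. Background

Put $K=K_0(\mathcal D)\cong\mathbb Z^n$. Let $\sigma=(Z,\mathcal P)$ be a stability condition and $E\neq0$ an object. We write $\phi^+_\sigma(E)$ and $\phi^-_\sigma(E)$ for the largest and smallest phases of the Harder–Narasimhan (HN) factors of $E$. The mass $m_\sigma(E)$ is the sum of $|Z|$ over these factors.

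For an interval $I$, the category $\mathcal P(I)$ consists of the objects whose HN phases all lie in $I$. It is closed under extensions and direct summands. Both $\mathcal P(b,b+1]$ and $\mathcal P[b,b+1)$ are hearts of bounded t-structures [B1, §3].

The topology on the space of locally finite stability conditions is induced by the generalised metric [B1, Proposition 8.1]
$$
d(\sigma,\tau)=\sup_{E\ne0}\Big\{|\phi^+_\sigma(E)-\phi^+_\tau(E)|,\ |\phi^-_\sigma(E)-\phi^-_\tau(E)|,\ \Big|\log\frac{m_\sigma(E)}{m_\tau(E)}\Big|\Big\}.
$$
*Rotation* by $s\in\mathbb R$ replaces $Z$ by $e^{-i\pi s}Z$ and lowers all phases by $s$. This is a continuous action of $\mathbb R$.

For $W\in\operatorname{Hom}(K,\mathbb C)$ put
$$
\|W\|_\sigma=\sup_{E\text{ semistable}}\frac{|W(E)|}{|Z(E)|}=\sup_{E\neq0}\frac{|W(E)|}{m_\sigma(E)}.
$$
The second expression gives
$$
\|W\|_\tau\le e^{d(\sigma,\tau)}\|W\|_\sigma. \tag{1}
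$$

Fix a norm on $K\otimes\mathbb R$. We say that $\sigma$ has the *support property* if $|Z(E)|/\|[E]\|$ has a positive lower bound on semistable objects. Equivalently, $\|W\|_\sigma<\infty$ for all $W$. In this case $|Z|$ has a positive lower bound on semistable objects. Hence $\mathcal P(I)$ has finite length for every interval $I$ of length less than $1$, and in particular $\sigma$ is locally finite. Bridgeland's deformation theorem therefore applies with the same constant $\epsilon=1/10$ at every point of $\operatorname{Stab}$.

**Deformation theorem** ([B1, Theorems 1.2 and 7.1, Lemmas 6.2 and 6.4]; see [B2, Theorem 2.4] for the admissible $\epsilon$). *The central charge map $\operatorname{Stab}\to\operatorname{Hom}(K,\mathbb C)$, $\tau\mapsto Z_\tau$, is a local homeomorphism. Put $r=\sin(\pi/10)$. Each $\sigma=(Z,\mathcal P)\in\operatorname{Stab}$ has an open neighbourhood $O_\sigma$ which maps homeomorphically onto the ball $\{W:\|W-Z\|_\sigma<r\}$, and such that $|\phi^\pm_\tau(E)-\phi^\pm_\sigma(E)|<1/10$ for all $\tau\in O_\sigma$ and $E\neq0$.*

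Thus $\operatorname{Stab}$ is a metrisable smooth manifold. A vector field on it is a smooth map $V\colon\operatorname{Stab}\to\operatorname{Hom}(K,\mathbb C)$. Its integral curves $\sigma_t=(Z_t,\mathcal P_t)$ satisfy $\frac{d}{dt}Z_t=V(\sigma_t)$.

**Lemma 1.** *Let $(\sigma_t)_{0\le t<t_*}$ be a maximal forward integral curve of a vector field $V$. If $t_*<\infty$, then $\|V(\sigma_t)\|_{\sigma_t}$ is unbounded as $t\to t_*$.*

*Proof.* Let $\tau\in O_\sigma$ and let $E$ be $\sigma$-semistable. The HN phases of $E$ for $\tau$ lie within $1/10$ of its $\sigma$-phase, so
$$
\cos(\pi/10)\,m_\tau(E)\le|Z_\tau(E)|\le(1+r)|Z(E)|.
$$
Hence $m_\tau(E)\le2|Z(E)|$, and therefore $\|\cdot\|_\sigma\le2\|\cdot\|_\tau$.

Suppose that $t_*<\infty$ and $\|V(\sigma_t)\|_{\sigma_t}\le C$ on $[s,t_*)$. Increase $s$ so that $2C(t_*-s)<r/2$, and take $\sigma=\sigma_s$. As long as the curve remains in $O_\sigma$ after time $s$, we have $\|Z_t-Z_s\|_\sigma\le 2C(t-s)<r/2$. So it never leaves the compact subset of $O_\sigma$ lying over the closed ball of radius $r/2$. An integral curve that stays in a compact set can be extended, which contradicts maximality. ∎

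## 3. The splitting lemma

**Lemma 2.** *Let $\mathcal A\subset\mathcal D$ be the heart of a bounded t-structure, and let $\theta\colon K\to\mathbb R$ be a homomorphism with $\theta\ge0$ on $\mathcal A$. Then there is a homomorphism $\mu\colon K\to\mathbb R$ such that*
$$
0\le\mu\le\theta\ \text{ on }\mathcal A,\qquad \mu=\theta\ \text{ on }\mathcal A\cap\mathcal H,\qquad \mu=0\ \text{ on }\mathcal A\cap\mathcal H[j]\ \text{ for all }j\ge2 .
$$

*Proof.* Subobjects, quotients and filtrations are taken in $\mathcal A$. Let $\mathcal L$ consist of the finite direct sums of objects of $\mathcal A\cap\mathcal H[j]$ with $j\le0$. Define $\mathcal R$ in the same way with $j\ge2$.

Every object of $\mathcal A$ is a direct sum of shifted modules, each lying in $\mathcal A$. There are no nonzero maps from $\mathcal H[j]$ to $\mathcal H[j']$ when $j>j'$. It follows that $\mathcal L$ is closed under subobjects and $\mathcal R$ is closed under quotients. Moreover,
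$$
\operatorname{Hom}(\mathcal L,\mathcal R[p])=0\qquad\text{for all }p\in\mathbb Z. \tag{2}
$$
For $p<0$ this holds because $\mathcal A$ is a heart, and for $p\ge0$ it holds by (H1).

Let $\mathcal C$ be the class of subquotients of objects of $\mathcal L$. We claim that *no nonzero $Y\in\mathcal C$ is a subquotient of an object of $\mathcal R$.* By the closure properties above, such a $Y$ would fit into exact sequences
$$
0\to L'\to L\to Y\to0,\qquad 0\to Y\to R\to R'\to0
$$
with $L,L'\in\mathcal L$ and $R,R'\in\mathcal R$. The first sequence and (2) give $\operatorname{Hom}(Y,\mathcal R[p])=0$ for all $p$. The second then gives $\operatorname{Hom}(Y,Y)=0$. This proves the claim.

Define the *weight* of a finite filtration of $E\in\mathcal A$ to be the sum of $\theta$ over those factors that lie in $\mathcal C$. Let $\mu(E)$ be the supremum of the weights of all finite filtrations of $E$. Then $0\le\mu(E)\le\theta(E)$. The one-step filtration shows that $\mu=\theta$ on $\mathcal L$, and the claim shows that $\mu=0$ on $\mathcal R$.

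It remains to check that $\mu$ is additive on an exact sequence $0\to E'\to E\to E''\to0$. Concatenating filtrations gives $\mu(E)\ge\mu(E')+\mu(E'')$. Conversely, a filtration of $E$ induces filtrations of $E'$ and $E''$, with exact sequences of factors
$$
0\to\operatorname{gr}_pE'\to\operatorname{gr}_pE\to\operatorname{gr}_pE''\to0 .
$$
If the middle term lies in $\mathcal C$, so do the outer terms. Since $\theta\ge0$ on $\mathcal A$, this gives $\mu(E)\le\mu(E')+\mu(E'')$. So $\mu$ defines a homomorphism on $K_0(\mathcal A)=K$. ∎

## 4. The width

Define continuous functions on $\operatorname{Stab}$ by
$$
\alpha(\sigma)=\max_l\phi_\sigma^+(S_l),\qquad \beta(\sigma)=\min_l\phi_\sigma^-(S_l),\qquad w=\alpha-\beta .
$$
By (H2), we have $\mathcal H\subset\mathcal P[\beta,\alpha]$. A *top module* for $\sigma$ is a nonzero semistable module of phase $\alpha(\sigma)$. A *bottom module* is one of phase $\beta(\sigma)$.

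**Lemma 3.** *Let $M$ be a module, and let $M'\to M\to M''$ be the triangle with $M'\in\mathcal P(b,\infty)$ and $M''\in\mathcal P(-\infty,b]$. If $b\ge\alpha-1$, then $M'$ is a module. If $b<\beta+1$, then $M''$ is a module. In particular, top and bottom modules exist.*

*Proof.* Suppose $b\ge\alpha-1$, and let $N[j]$ be a summand of $M'$, with $N$ a nonzero module. Comparing phases gives $\alpha+j>b$, so $j\ge0$. Since $\operatorname{Hom}(N[j],M''[-1])=0$, the map $N[j]\to M$ is nonzero, so $j\le0$.

Suppose $b<\beta+1$, and let $N[j]$ be a summand of $M''$, with $N$ a nonzero module. Then $\beta+j\le b$, so $j\le0$. Since $\operatorname{Hom}(M'[1],N[j])=0$, the map $M\to N[j]$ is nonzero, so $j\ge0$.

To obtain a top module, take a simple module $M$ with $\phi^+(M)=\alpha$, and take $b$ just below $\alpha$. To obtain a bottom module, take one with $\phi^-(M)=\beta$, and take $b=\beta$. ∎

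The functions $\alpha$ and $\beta$ need not be differentiable, so we compare them with smooth functions. Let $\sigma_t$ be an integral curve of $V$, and let $X$ be a $\sigma_{t_0}$-semistable module of phase $\phi$. For $t$ near $t_0$, let $\psi_X(t)$ be the smooth branch of $\frac1\pi\arg Z_t(X)$ with $\psi_X(t_0)=\phi$. The HN phases of $X$ for $\sigma_t$ are close to $\phi$, and $Z_t(X)$ is the sum of the central charges of the HN factors. So $\psi_X(t)$ lies between the smallest and largest of these phases. Thus, for $t$ near $t_0$,
$$
\beta(\sigma_t)\le\psi_X(t)\le\alpha(\sigma_t),\qquad\text{and}\qquad 
\psi_X'(t_0)=\frac1\pi\operatorname{Im}\frac{V(\sigma_{t_0})(X)}{Z_{t_0}(X)} . \tag{3}
$$

## 5. Two flows

**Proposition 4.** *There is a vector field on $\operatorname{Stab}$ whose integral curves exist for all $t\ge0$ and have the following property: if $w(\sigma_0)<c$, then $w(\sigma_t)<\max(2,c-t)$ for all $t\geq0$.*

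*Proof.* **Local construction.** Fix $\sigma=(Z,\mathcal P)$ with $w(\sigma)\ge2$, and write $\alpha=\alpha(\sigma)$ and $\beta=\beta(\sigma)$. We find a $W\in\operatorname{Hom}(K,\mathbb C)$ such that
$$
\|W\|_\tau<5,\qquad \frac1\pi\operatorname{Im}\frac{W(T)}{Z_\tau(T)}<-1,\qquad W(B)=0 \tag{4}
$$
for all $\tau$ near $\sigma$, all top modules $T$ for $\tau$, and all bottom modules $B$ for $\tau$.

Apply Lemma 2 to
$$
\mathcal A=\mathcal P[\alpha-\tfrac12,\alpha+\tfrac12),\qquad\theta=\operatorname{Re}(e^{-i\pi\alpha}Z),
$$
and put $W=-4i\,e^{i\pi\alpha}\mu$. Every semistable object has a shift in $\mathcal A$, where $0\le\mu\le\theta\le|Z|$. Hence $\|W\|_\sigma\le4$.

Let $j$ be the integer with $\beta+j\in[\alpha-\frac12,\alpha+\frac12)$. Since $w(\sigma)\ge2$, we have $j\ge2$. Choose $0<\eta<1/100$ with $\beta+j+2\eta<\alpha+\frac12$, and let $d(\sigma,\tau)<\eta$. The first condition in (4) follows from (1).

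The numbers $\alpha(\tau)$ and $\beta(\tau)$ lie within $\eta$ of $\alpha$ and $\beta$ respectively. Since $\mathcal H\subset\mathcal P[\beta,\alpha]$, this gives
$$
T\in\mathcal P(\alpha-2\eta,\alpha],\qquad B\in\mathcal P[\beta,\beta+2\eta).
$$
Thus $B[j]\in\mathcal A\cap\mathcal H[j]$, and so $W(B)=0$. Also $T\in\mathcal A\cap\mathcal H$, and so
$$
\mu(T)=\theta(T)\ge\cos(2\pi\eta)\,m_\sigma(T)\ge e^{-\eta}\cos(2\pi\eta)\,|Z_\tau(T)| .
$$
Therefore
$$
\frac1\pi\operatorname{Im}\frac{W(T)}{Z_\tau(T)}
=-\frac4\pi\cos\big(\pi(\alpha-\alpha(\tau))\big)\frac{\mu(T)}{|Z_\tau(T)|}
\le-\frac4\pi e^{-\eta}\cos(\pi\eta)\cos(2\pi\eta)<-1 .
$$

**Patching.** For fixed $\tau$, each condition in (4) is convex in $W$. Use a smooth partition of unity to combine these constant local vector fields with the zero field on the open set $\{w<2\}$. The result is a vector field $V$ such that $\|V(\tau)\|_\tau<5$ everywhere, and $V(\tau)$ satisfies (4) whenever $w(\tau)\ge2$. By Lemma 1, its integral curves exist for all $t\ge0$.

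**The estimate.** Put $h(t)=\max(2,c-t)$. If the estimate fails, there is a first time $t_0>0$ with $w(\sigma_{t_0})=h(t_0)\ge2$. Choose top and bottom modules $T$ and $B$ for $\sigma_{t_0}$. By (3) and (4), the function $\psi_T-\psi_B$ has value $h(t_0)$ and derivative less than $-1$ at $t_0$. For $t$ slightly smaller than $t_0$, we get
$$
w(\sigma_t)\ge\psi_T(t)-\psi_B(t)>h(t_0)+(t_0-t)\ge h(t).
$$
This contradicts the choice of $t_0$. ∎

For $a>0$, consider the open set
$$
U_a=\{\sigma\in\operatorname{Stab}: -a<\beta(\sigma)\text{ and }\alpha(\sigma)<a\}.
$$
Let $\dim\colon K\to\mathbb Z$ be the homomorphism sending a module to its total dimension. We regard it as a constant vector field on $\operatorname{Stab}$. Its integral curves have central charges $Z_t=Z+t\dim$.

**Proposition 5.** *An integral curve of $\dim$ that starts in $U_1$ exists and stays in $U_1$ for all $t\ge0$.*

*Proof.* Let $(\sigma_t)_{0\le t<t_*}$ be the maximal forward integral curve starting at $\sigma_0=(Z,\mathcal P)\in U_1$. Choose $a\in(\frac12,1)$ with $\sigma_0\in U_a$.

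Suppose that $\alpha(\sigma_t)$ reaches $a$ for the first time at $t_0$, and let $T$ be a top module for $\sigma_{t_0}$. By (3),
$$
\psi_T'(t_0)=-\frac{\sin(\pi a)\dim T}{\pi|Z_{t_0}(T)|}<0 .
$$
So $\alpha(\sigma_t)\ge\psi_T(t)>a$ slightly before $t_0$, a contradiction. The same argument with a bottom module shows that $\beta(\sigma_t)$ never reaches $-a$. Thus $\sigma_t\in U_a$, and so $\mathcal H\subset\mathcal P_t(-a,a)$, for all $t<t_*$.

It remains to show that $t_*=\infty$. Let $0<t<t_*$, and let $X$ be a $\sigma_t$-semistable module. Lemma 3, applied to $\sigma_0$ with $b=0$, gives a triangle $X'\to X\to X''$ of *modules* with
$$
X'\in\mathcal P(0,a),\qquad X''\in\mathcal P(-a,0].
$$
We use $\operatorname{Im}Z_t=\operatorname{Im}Z$ to show that one of $X'$ and $X''$ vanishes.

* Suppose the $\sigma_t$-phase of $X$ is positive. Then $X$ and $X'[1]$ lie in $\mathcal P_t(0,\infty)$, so the module $X''$ lies in $\mathcal P_t(0,a)$. But $\operatorname{Im}Z_t(X'')=\operatorname{Im}Z(X'')\le0$, so $X''=0$.
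* Otherwise $X$ and $X''[-1]$ lie in $\mathcal P_t(-\infty,0]$, so the module $X'$ lies in $\mathcal P_t(-a,0]$. Then $\operatorname{Im}Z(X')=\operatorname{Im}Z_t(X')\le0$, so $X'=0$.

In both cases $Z(X)$ lies in the sector $\{|\arg z|\le\pi a\}$. The point $-t\dim X$ has distance $t\sin(\pi a)\dim X$ from this sector. Hence
$$
|Z_t(X)|=|Z(X)+t\dim X|\ge t\sin(\pi a)\dim X .
$$
By (H1), every object of $\mathcal P_t(\phi)$ is a direct sum of shifted semistable modules lying in $\mathcal P_t(\phi)$. So $\|\dim\|_{\sigma_t}\le1/(t\sin\pi a)$, and Lemma 1 gives $t_*=\infty$. ∎

## 6. Proof of Theorem B

We first check that the central charge identifies $U_{1/2}$ with the nonempty convex set
$$
\Omega=\{Z\in\operatorname{Hom}(K,\mathbb C):\operatorname{Re}Z(S_l)>0\text{ for }l=1,\dots,n\}.
$$
A stability condition is the same as a heart together with a stability function having the HN property, and that property is automatic on a heart of finite length [B1, Propositions 5.3 and 2.4]. We use this with phases in $(-\frac12,\frac12]$.

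If $\sigma\in U_{1/2}$, then $Z\in\Omega$ and $\mathcal H\subset\mathcal P(-\frac12,\frac12]$. Nested hearts of bounded t-structures are equal, so $Z$ determines $\sigma$. Conversely, each $Z\in\Omega$ defines a stability condition with $\mathcal P(-\frac12,\frac12]=\mathcal H$. On $\mathcal H$ we have $\operatorname{Re}Z\ge\varepsilon\dim$ for some $\varepsilon>0$, so this stability condition has the support property and lies in $U_{1/2}$. Thus $U_{1/2}\to\Omega$ is a bijective local homeomorphism, and $U_{1/2}$ is contractible.

Now let $\Sigma\subset\operatorname{Stab}$ be compact. We homotope its inclusion into $U_{1/2}$ in three steps.

1. Choose $c>\max_\Sigma w$, and run the flow of Proposition 4 for time $c$. This moves $\Sigma$ into $\{w<2\}$.
2. Rotate each resulting point $\sigma$ by $s\,(\alpha(\sigma)+\beta(\sigma))/2$, with $s$ running from $0$ to $1$. The image is now a compact subset of $U_1$.
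3. Run the flow of Proposition 5. By compactness, there is a time $t$ at which $Z+t\dim\in\Omega$ for every point of this subset. The top and bottom modules then have phases in $(-1,1)$ and central charges with positive real part. So their phases lie in $(-\frac12,\frac12)$, and the image lies in $U_{1/2}$.

Hence every map from a sphere $S^m$, $m\ge0$, to $\operatorname{Stab}$ is null-homotopic. In particular, $\operatorname{Stab}$ is path-connected. A metrisable manifold has the homotopy type of a CW complex, so $\operatorname{Stab}$ is contractible by Whitehead's theorem. ∎

## 7. Proof of Theorem A

By Theorem B, it suffices to prove the following lemma. The dichotomy according to the value of $Z(\delta)$ also appears in the proof of [HKK, Theorem 6.2].

**Lemma 6.** *In the setting of Theorem A, every locally finite stability condition $(Z,\mathcal P)$ has the support property.*

*Proof.* By local finiteness, each semistable object is a finite iterated extension of stable objects of the same phase. So it suffices to bound $|Z(E)|/\|[E]\|$ from below for stable $E$.

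The endomorphism ring of a stable object is a finite-dimensional division algebra over $k$, hence equal to $k$. By (H1), a stable object is therefore a shift of a module $X$ with $\operatorname{End}X=k$. If $X$ has dimension vector $(x_1,x_2,x_3)$, the Euler form of $Q$ gives
$$
\tfrac12\big((x_1-x_2)^2+(x_2-x_3)^2+(x_1-x_3)^2\big)=\dim\operatorname{End}X-\dim\operatorname{Ext}^1(X,X)\le1 .
$$
So the classes of stable objects lie in finitely many cosets $\gamma+\mathbb Z\delta$, where $\delta=(1,1,1)$.

Suppose $Z(\delta)\ne0$. On each coset,
$$
\frac{|Z(\gamma+m\delta)|}{\|\gamma+m\delta\|}\longrightarrow\frac{|Z(\delta)|}{\|\delta\|}>0\qquad\text{as }|m|\to\infty .
$$
Since $Z$ vanishes on no stable object, the required bound follows.

Suppose $Z(\delta)=0$. Then $Z$ takes only finitely many values on stable objects. After a rotation, none of these values is real. There is then an $\varepsilon>0$ with $\operatorname{Im}Z\ge\varepsilon$ on all nonzero objects of the heart $\mathcal P(0,1]$. So every object $E$ of this heart has finite length, at most $|Z(E)|/\varepsilon$. The classes of the simple objects of the heart therefore form a basis of $K$, and the length of $E$ is the $\ell^1$-norm of $[E]$ in this basis. This is the support property. ∎

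This completes the proof of Theorem A.

**Remarks.**

1. The proof of Theorem B uses only (H1) and (H2), so it applies to every finite-dimensional hereditary algebra.
2. The only property of the triangular quiver used in Lemma 6 is that its Euler quadratic form descends to a positive definite form on $K/\mathbb Z\delta$. This holds for every acyclic quiver of affine type, with $\delta$ the minimal positive imaginary root. So Theorem A holds as stated, for all locally finite stability conditions, in affine types $A$, $D$ and $E$.
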